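\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\uu}{\mathfrak u}
\newcommand{\cc}{\mathfrak c}\newcommand{\dd}{\mathfrak d}\newcommand{\fa}{\mathfrak a}
\newcommand{\s}{\mathfrak s}\newcommand{\D}{\mathcal D}\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathbf H}\newcommand{\Y}{\mathbf Y}\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}\newcommand{\PP}{\mathsf P}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\quo}{/\!/}
\DeclareMathOperator{\EP}{EP}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
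\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Strong multiplicity one for hyperspherical varieties]{Local multiplicities and the strong multiplicity one property for $p$-adic hyperspherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a geometric formula for the Euler--Poincar\'e multiplicity of the branching problem attached to a hyperspherical variety. Weil representations and Whittaker inductions are both allowed, and the $p$-adic field is arbitrary. As an application, suppose that the general fibre of the invariant moment map is one free orbit. We show that the Euler--Poincar\'e multiplicities of a stable virtual representation, summed over the relevant pure inner forms, add up to its Whittaker multiplicity. In particular a supercuspidal Vogan packet has exactly one distinguished member. No classification of the models is used.
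\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local Gan--Gross--Prasad conjectures \cite{GGP12} predict that a generic Vogan packet has exactly one member with a Bessel or Fourier--Jacobi functional. Over $p$-adic fields this is a theorem, through the work of Waldspurger, M\oe glin, Beuzart-Plessis, Gan, Ichino and Atobe (see \cite{Wal10,Wal12,BP16,GI16,Ato18}). The same uniqueness was found for other spherical models by Wan and Zhang \cite{Wan19,WZ23}, and by Le \cite{Le25a,Le25b} for the twisted model of \cite{GGP23}. Apart from arguments by theta correspondence, these proofs have two steps. A local trace formula, built for the model at hand, expresses the multiplicity through the character. An explicit computation then shows that all terms but one cancel in the sum over pure inner forms. We give general versions of both steps, in the framework of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}.

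Let $F$ be a finite extension of $\mathbb Q_p$. A \emph{datum} $\D=(G,H,\iota,S)$ consists of connected reductive groups $H\subset G$, a homomorphism $\iota:\mathrm{SL}_2\to G$ commuting with $H$, and a symplectic representation $S$ of $H$, all defined over $F$. It determines a group $\HH=H\ltimes U$ with $U$ unipotent, and a symplectic $H$-module $V\supset S$ (Section \ref{s:data}). Suppose that the Weil representation of $V$ has been split over $H(F)$. It then gives a representation $\omega$ of $\HH(F)$, which is a character if $V=0$. For a finite length representation $\pi$ of $G(F)$, put
\[
m(\pi)=\dim\Hom_{\HH(F)}(\pi\otimes\omega,\mathbb C),\qquad
\EP(\pi)=\sum_i(-1)^i\dim\Ext^i_{\HH(F)}(\pi\otimes\omega,\mathbb C).
\]
The second number was introduced into branching problems by Prasad \cite{Pra18}.

The datum also determines a Hamiltonian $G$-variety $M=G\times^H\Sigma$, where $\Sigma$ is an $H$-module, and an invariant moment map $\chi:\Sigma\to\cc=\g\quo G$. We call $\D$ \emph{coisotropic} if $F[\Sigma]^H$ is finite over $F[\cc]$. This holds whenever $M$ is coisotropic in the usual sense (\cite[\S1]{Los09}, \cite[\S3.5]{BZSV}). By the structure theorem of \cite[\S3.6]{BZSV}, it therefore covers the hyperspherical varieties whose group $H$ is connected. We call $\D$ \emph{principal} if moreover the general geometric fibre of $\chi$ is a single free $H$-orbit. This is the geometric feature of the strongly tempered models studied in \cite{WZ23,MWZ24}. For the unitary Bessel models and the twisted models it is checked in \cite[\S10]{BP20} and \cite[\S6]{Le25b}.

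Each $\alpha\in H^1(F,H)$ gives a twisted datum $\D^\alpha$, whose group $G^\alpha$ is a pure inner form of $G$. The Weil representations $\omega^\alpha$ have to be normalized compatibly. We assume that they form a \emph{stable family} in the sense of Section \ref{s:stable}. Such a family exists if $V=0$, and more generally if $H$ acts on $V$ through a product of unitary and general linear groups. The results recalled above have the following common form. Here $d_\pi$ is the dimension of the representation of the component group attached to $\pi$.

\begin{conjecture}\label{conj}
Let $\D$ be principal, with $G$ quasi-split, and let $\phi$ be a tempered $L$-parameter for $G$. Then $\sum_{\alpha\in H^1(F,H)}\sum_{\pi\in\Pi_\phi(G^\alpha)}d_\pi\,m(\pi)=1$.
\end{conjecture}

\subsection{Main results}
Let $\epsilon(G^\alpha)$ be the Kottwitz sign. Class functions $\theta^\alpha$ on the groups $G^\alpha(F)$ form a \emph{stable family} if $\epsilon(G^\alpha)\theta^\alpha(g)$ depends only on the geometric conjugacy class of the strongly regular element $g$.

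\begin{theorem}\label{main}
Let $\D$ be principal, with $G$ quasi-split, and let $(\omega^\alpha)$ be a stable family of Weil representations. Let $\pi^\alpha$ be virtual finite length representations of the groups $G^\alpha(F)$ whose characters form a stable family. Then
\[
\sum_{\alpha\in H^1(F,H)}\EP(\pi^\alpha)=\dim\mathrm{Wh}(\pi^1),
\]
where the right side is the virtual dimension of the space of Whittaker functionals, for any Whittaker datum.
\end{theorem}

Temperedness and the local Langlands correspondence play no role here. For $\mathrm{GL}_n\subset \mathrm{GL}_{n+1}\times \mathrm{GL}_n$ the statement is a theorem of Prasad \cite{Pra18}. The next corollary uses two standard properties of a tempered packet. First, the characters of $\pi^\alpha=\sum_{\pi\in\Pi_\phi(G^\alpha)}d_\pi\pi$ form a stable family. Second, $\dim\mathrm{Wh}(\pi^1)=1$.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, let $\phi$ be a parameter whose packets have these two properties. Then the identity of Conjecture \ref{conj} holds with $\EP$ in place of $m$. Suppose also that $H\cap Z_G$ is anisotropic and that the packets $\Pi_\phi(G^\alpha)$ consist of supercuspidal representations. Then exactly one pair $(\alpha,\pi)$ has $m(\pi)\neq0$, and for this pair $m(\pi)=d_\pi=1$.
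\end{corollary}

This reduces Conjecture \ref{conj} to the vanishing of higher $\Ext$ groups for tempered representations. We do not prove that vanishing beyond the supercuspidal case. Nor do we identify the distinguished member by root numbers.

\subsection{Geometric formula for $\EP(\pi)$}
For semisimple $x\in H(F)$, let $\D_x=(G_x,H_x,\iota,S^x)$ be the descendant of $\D$. Let $A_x$ be the largest subtorus of $H_x$ that is central in $G_x$ and acts trivially on $S^x$. Let $\Gamma$ be the set of semisimple classes $x$ for which $A_x$ is anisotropic, with the measure of Section \ref{s:geom}. Write $c_{\theta_\pi,O}(x)$ for the coefficients of the local character expansion of $\pi$ at $x$. Write $\Theta_\omega(x)$ for the character of the Weil representation of $(1-x)V$ at $x$, and $D^{\HH}$ for the Weyl discriminant. Finally, let $\delta(x)$ be the least value of $|z-1|$ over the eigenvalues $z\ne1$ of $x$ on $\g\oplus S$, with $\delta(x)=1$ if there are none.

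\begin{theorem}\label{geom}
There are constants $n_O(\D')$, attached to the coisotropic data $\D'=(G',H',\iota',S')$ and the nilpotent orbits $O\subset\g'(F)$, with the following property. If $\D$ is coisotropic and $\pi$ has finite length, then the groups $\Ext^i_{\HH(F)}(\pi\otimes\omega,\mathbb C)$ are finite-dimensional, almost all of them vanish, and
\[
\EP(\pi)=\lim_{s\to0^+}\int_\Gamma D^{\HH}(x)\,\Theta_\omega(x)\sum_O n_O(\D_x)\,c_{\theta_\pi,O}(x)\,\delta(x)^s\,dx .
\]
Moreover $n_O(\D')=0$ unless $O$ is regular and the integer $b(\D')$ of \eqref{eq:b} is zero.
\end{theorem}

The constants are defined recursively by \eqref{eq:n}, and may depend on our choice of regularizing factor. Theorem 1.3 of \cite{Le25b} is a formula of this kind for one family of models with $V\neq0$, for tempered $\pi$ and odd $p$. The Weil indices and the determinant factor in that formula correspond to our $\Theta_\omega$. For $V=0$ the formula has the shape proposed by Wan \cite{Wan22}; we do not compare the constants with those of \cite{Wan22}.

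We use no local trace formula. Instead we compute the homology of $\pi\otimes\omega$ from finite-dimensional coefficient spaces on a complex of lattices. This idea goes back to Schneider and Stuhler \cite{SS97}, and was developed by Meyer and Solleveld \cite{MS10}. Our coefficient spaces adapt those of Rodier and of M\oe glin and Waldspurger \cite{Rod75,MW87}. They are controlled by localizing vectors in phase space, in the spirit of Nelson and Venkatesh \cite{NV21}. The key point is that nilpotent points of $\Sigma$ are unstable under $H$, so that high frequencies contribute no homology. Finiteness of $\Ext$ groups for spherical varieties with finite multiplicities is due to Aizenbud and Sayag \cite{AS20}. The passage from germs to an integral formula, by descent and homogeneity, follows \cite{Wal10,BP20}.

Theorem \ref{main} comes from a symmetry of this formula. Twisting by $H^1(F,A_x)$ leaves $\D_x$ unchanged and multiplies the term at $x$ by a character. For principal data, invariant theory shows that this character is nontrivial at every $x\neq1$ that can contribute. The remaining term counts the rational points of a symplectic reduction, and that reduction is a point.

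\subsection{Organization of the paper}
Section \ref{sec2} fixes notation. Section \ref{sec3} computes traces on $\pi\otimes\omega$ after localization in phase space. Section \ref{sec4} expresses $\EP(\pi)$ as a finite alternating sum of such traces. Section \ref{sec5} evaluates this sum and proves Theorem \ref{geom}. Section \ref{sec6} proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminaries}\label{sec2}

\subsection{Groups, measures and notations}
Let $\mathcal O$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q=|\varpi|^{-1}$. Fix a character $\psi$ of $F$ with conductor $\mathcal O$, and put $\psi_r(z)=\psi(\varpi^{-2r}z)$. Varieties are identified with their sets of $F$-points, except in arguments of algebraic geometry. Haar measures on a group and on its Lie algebra correspond under the exponential map. Symplectic manifolds carry the Liouville measure defined by $\psi$. We write $\Av$ for the average over a compact group and $\Lambda^\perp$ for the dual of a lattice $\Lambda$. We identify $\g^*$ with $\g$ by the trace form $(\ ,\ )$ of a faithful representation; this form is regarded as part of the datum and is inherited by descendants and twists. For semisimple $x$, a subscript $x$ on a group denotes the connected centralizer, and $D^H(x)=|\det(1-x\mid\h/\h_x)|$. The functions $D^U$ and $D^{\HH}=D^HD^U$ are defined in the same way.

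A \emph{domain} in $\h$ is an open and closed $H$-invariant subset on which the invariant polynomials are bounded.

\begin{lemma}\label{l:git}
Let $W$ be an algebraic representation of $H$.
\begin{enumerate}
\item If $w\in W(F)$ is unstable, then $0$ lies in the closure of $H(F)w$. If moreover $Y\in\h$ kills $w$, then every invariant polynomial on $\h\oplus W$ takes the same value at $(Y,w)$ and at $(Y,0)$.
\item A subset of $W(F)$ on which the invariant polynomials are bounded lies in $H(F)C$ for some compact set $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Kempf \cite[Corollaries 3.5 and 4.3]{Kem78}, there is a cocharacter over $F$ that contracts $w$ to $0$ and whose parabolic subgroup contains the stabilizer of $w$. It sends $(Y,w)$ and $(Y,0)$ to the same limit. This proves (1).

For (2), put $n(w)=\inf_h|hw|$. Suppose that $n(w_k)\to\infty$ on the subset. Move $w_k$ in its orbit so that $|w_k|\le2n(w_k)$, and rescale it to have norm $1$. A limit point $w$ is unstable, so $|hw|<1/2$ for some $h$. This contradicts $n\geq1/2$ on the rescaled sequence.
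\end{proof}

By (2) and scaling, every invariant neighbourhood of $0$ in $\h$ contains a domain containing $0$. In particular a locally constant invariant function is constant on a small enough such domain.

\begin{lemma}\label{l:phase}
Let $\varphi$ be an analytic function on an $F$-manifold, $a$ a locally constant function with compact support, and $K$ a closed subset. Fix a family of analytic vector fields. Suppose that at each point of $K\cap\operatorname{supp}a$ some field $\zeta$ of the family has $\zeta\varphi\neq0$. Then there is $r_0$ such that $\int a\,\psi_r(\varphi)\,d\mu=0$ for all $r\ge r_0$ and all Radon measures $\mu$ on $K$ that are preserved by the local flows of the family. The bound $r_0$ is uniform in compact families of pairs $(a,\varphi)$.
\end{lemma}
\begin{proof}
We may assume that $a$ is the indicator function of a small neighbourhood on which $\zeta\varphi\ne0$. The flow of $\zeta$ for times in a small ball preserves $a$ and $\mu$. Along each flow line, $\varphi$ maps this ball onto a ball of fixed radius and scales the measure by a constant. The average of $\psi_r(\varphi)$ along the flow line therefore vanishes for large $r$.
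\end{proof}

Thus two amplitudes that agree on the critical set of $\varphi$ have the same integral for large $r$.

\subsection{Hamiltonian data}\label{s:data}
The cocharacter $\lambda(a)=\iota(\mathrm{diag}(a,a^{-1}))$ gives a grading $\g=\bigoplus\g_i$. Let $f_+\in\g_2$ and $f\in\g_{-2}$ be the images of the standard nilpotent elements, and let $\s$ be the centralizer of $f_+$. Put
\[
\uu=\bigoplus_{i>0}\g_i,\qquad U=\exp\uu,\qquad \HH=H\ltimes U,\qquad V=S\oplus\g_1,
\]
where $\g_1$ has the symplectic form $\langle v,w\rangle=-(f,[v,w])$. For $N\in\uu$, let $N_1$ be its component in $\g_1$. The group $\HH$ acts on $\X=\g\oplus V$. Here $H$ acts linearly, and $e^N(\xi,v)=(\Ad(e^N)\xi,v+N_1)$. The moment map is
\[
\nu(\xi,v)(Y+N)=(\xi,Y+N)+\tfrac12\langle Yv,v\rangle+\langle N_1,v\rangle-(f,N)\qquad(Y\in\h,\ N\in\uu).
\]
Write $\nu_H$ and $\nu_U$ for its two components, and put
\[
\X_0=\nu_U^{-1}(0),\qquad R=(f+\s)\times S,\qquad\Sigma=R\cap\nu_H^{-1}(0).
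\]
By \cite[Lemma 2.1 and \S3]{GG02}, the action map $U\times R\to\X_0$ is an isomorphism, and $R$ is the Poisson reduction of $\X$ by $U$. We regard $R$ as a vector space with origin $m_0=(f,0)$. A point $(\xi,v)$ is called \emph{nilpotent} if $\xi$ is. The linear map
\[
\kappa(\xi,v)=(\varpi^2\Ad(\lambda(\varpi))\xi,\ \varpi v)
\]
commutes with $H$, contracts $R$ to $m_0$, and multiplies $\nu_H$ by $\varpi^2$.

An adjoint orbit $O\subset\g(F)$ has a Liouville measure $\mu_O$, which is a Radon measure on $\g$ \cite{Rao72}. The reduction of $O\times V$ is $R\cap(O\times S)$, of dimension
\[
d(O)=\dim O+\dim V-2\dim U.
\]
Its Liouville measure $\mu_O^R$ is a Radon measure on $R$, by transversality, and is preserved by Hamiltonian flows. We extend $\mu\mapsto\mu^R$ linearly to finite combinations of orbital measures.

As an $H$-variety, $\Sigma$ is the self-dual module $(\s\cap\h^\perp)\oplus S$. The map $\chi$ sends $(\xi,v)$ to the image of $\xi$ in $\cc$. If $\D$ is coisotropic, the nilpotent points of $\Sigma$ are unstable. Let $C_\D$ be the subgroup of $H\cap Z_G$ acting trivially on $S$, and let $A$ be its identity component. Thus $x\in C_{\D_x}$, and $A_x$ is the identity component of $C_{\D_x}$. Put
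\begin{equation}\label{eq:b}
d_{\rm reg}=\dim\s-\rk G+\dim S,\qquad b(\D)=2(\dim H-\dim A)-d_{\rm reg}.
\end{equation}
The number $d_{\rm reg}$ is the value of $d(O)$ for regular $O$.

\begin{lemma}\label{l:dim}
Let $\D$ be coisotropic. Then every descendant $\D_x$ is coisotropic. The fibres of $\chi$ have dimension at most $d_{\rm reg}/2$, and $b(\D)\ge0$. If $b(\D)=0$, then $\chi(\Sigma)$ has dimension $\rk G-\dim A$.
\end{lemma}
\begin{proof}
The space $\Sigma$ for $\D_x$ is $\Sigma^x$, and $\Sigma^x\quo H_x\to\Sigma\quo H$ is finite by Luna's theorem \cite{Lun75}. This gives the first claim.

Let $T$ be a maximal torus of $H$. The null cone of $\Sigma$ is a finite union of sets $H\Sigma_+$, where $\Sigma_+$ is the sum of the positive weight spaces for a general cocharacter of $T$. Each $\Sigma_+$ is stable under a Borel subgroup of $H$. Hence the null cone has dimension at most
\[
\tfrac12(\dim H-\dim T)+\tfrac12(\dim\Sigma-\dim\Sigma^T).
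\]
Now $\dim\Sigma=\dim\s-\dim H+\dim S$ and $\dim\Sigma^T\ge\rk G-\dim T$, so this bound is at most $d_{\rm reg}/2$. As $\chi$ is homogeneous, the same bound holds for all its fibres.

Every point $(\xi,v)\in\Sigma$ has $\xi\perp\fa$, so $\dim\chi(\Sigma)\le\rk G-\dim A$. On the other hand $\dim\chi(\Sigma)\geq\dim\Sigma-d_{\rm reg}/2=\rk G-\dim A-b(\D)/2$. The last two claims follow.
\end{proof}

\subsection{Quasi-characters}\label{s:qc}
Put $\hat\mu(X)=\int\psi((\xi,X))\,d\mu(\xi)$, as a generalized function. A class function $\theta$ on $G$ is a \emph{quasi-character} if, for every semisimple $x$,
\[
\theta(xe^X)=\sum_Oc_{\theta,O}(x)\,\hat\mu_O(X)
\]
on an invariant neighbourhood of $0$ in $\g_x$. The sum runs over the nilpotent orbits of $\g_x$. Quasi-characters on $\g$ are defined in the same way. By Harish-Chandra \cite{HC99}, the character $\theta_\pi$ of a finite length representation is a quasi-character, and so is $\hat\mu_O$ for every orbit $O$.

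Suppose that $G$ is quasi-split. The adjoint group permutes the regular nilpotent orbits transitively. Hence, if $\theta$ is stable, $c_{\theta,O}(1)$ has the same value $c_\theta(1)$ for all regular $O$. For the character of a virtual representation this value is the Whittaker multiplicity \cite{Rod75,MW87,Var14}.

Let $T_{\rm qd}$ be a maximal torus of a Borel subgroup over $F$, and let $\mu_\xi$ be the measure on the orbit of a regular element $\xi\in\mathfrak t_{\rm qd}$. We recall from \cite[\S3.4]{BP20} that $\hat\mu_\xi$ is supported on the conjugates of $\mathfrak t_{\rm qd}$. There it equals $D^G(X)^{-1/2}\sum_w\psi((w\xi,X))$, where $w$ runs over the rational Weyl group. It is stable, and its coefficient at $0$ is $1$ for every regular nilpotent orbit.

\section{Weil representations and localized traces}\label{sec3}

\subsection{The Weil representation}
Let $\rho$ be the irreducible smooth representation of the Heisenberg group of $V$ with $\rho(v)\rho(w)=\psi(\frac12\langle v,w\rangle)\rho(v+w)$. An automorphism $\mathsf A$ of its space \emph{implements} $g\in \mathrm{Sp}(V)$ if $\mathsf A\rho(v)=\rho(gv)\mathsf A$ for all $v$. We use two standard descriptions of the distribution $w\mapsto\tr(\mathsf A\rho(w))$ (see \cite{Tho08,AP14}).
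\begin{itemize}
\item[(W1)] If $1-g$ is invertible, it is the function $\tr(\mathsf A)\,\psi(Q_g(w))$, where the quadratic form $Q_g$ depends analytically on $g$.
\item[(W2)] If $1+g$ is invertible, it equals $c(\mathsf A)\int_V\psi\bigl(\langle\frac{g-1}{g+1}v,v\rangle+\langle w,v\rangle\bigr)\,dv$.
\end{itemize}
The nonzero numbers $\tr(\mathsf A)$ and $c(\mathsf A)$ are invariant under conjugation and locally constant in smooth families.

A \emph{Weil representation} for $\D$ is a smooth representation $\omega$ of $H(F)$ such that $\omega(h)$ implements $h$. We extend it to $\HH$ by $\omega(e^N)=\psi(-(f,N))\rho(N_1)$. Descendants need not have a Weil representation, so we also use a weaker notion. A \emph{Weil section} on an invariant open and closed set $\Omega\subset H$ is a smooth family of operators $\omega(h)$, $h\in\Omega$, implementing $h$ and compatible with conjugation. We write $c_\omega(h)=c(\omega(h))$. Near the unipotent elements there is a canonical section $\omega_0$, defined by $c_{\omega_0}=1$.

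Let $t\in\Omega$ be semisimple, so that $V=V^t\oplus(1-t)V$. For $Y$ in a small domain around $0$ in $\h_t$, write $\omega(te^Y)=\omega_0(e^Y)\otimes\mathsf A(Y)$. The function $\tr\mathsf A(Y)$ is invariant and locally constant, hence constant if the domain is small. We denote its value by $\Theta_\omega(t)$. Then
\begin{equation}\label{eq:mult}
\Theta_\omega(te^Y)=\Theta_\omega(t)\,\Theta_{\omega_0}(e^Y)
\end{equation}
for small semisimple $Y$. If $1+t$ is invertible on $V$, then (W2) gives the Fresnel integral
\begin{equation}\label{eq:fresnel}
\Theta_\omega(t)=c_\omega(t)\int_{(1-t)V}\psi\Bigl(\Bigl\langle\frac{t-1}{t+1}v,v\Bigr\rangle\Bigr)dv .
\end{equation}
The even power series $\mathsf b(z)=\bigl((z/2)/\tanh(z/2)\bigr)^{1/2}$ satisfies
\begin{equation}\label{eq:cayley}
\langle\tanh(Y/2)\,\mathsf b(Y)v,\mathsf b(Y)v\rangle=\tfrac12\langle Yv,v\rangle .
\end{equation}
In particular $\Theta_{\omega_0}(e^Y)=\int_{YV}\psi(\frac12\langle Yv,v\rangle)\,dv$ for small semisimple $Y$.

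\subsection{Frequency projectors}
Let $\pi$ have finite length, let $\omega$ be a Weil representation, and put $\W=\pi\otimes\omega$. Set $a_r=\lambda(\varpi^{-r})$ and
\[
\Pi_r(g)=\pi(g)\otimes\omega(a_rga_r^{-1})\qquad(g\in\HH).
\]
The operator $\pi(a_r)$ intertwines $\Pi_r(g)$ with $\Pi_0(a_rga_r^{-1})$. For a compact open set $E\subset\X$ and large $r$, define, with self-dual measures,
\[
\PP_r[E]=\int_{\g\oplus V}\Bigl(\int_E\psi\bigl(-(\xi,X)-\langle w,v\rangle\bigr)\,d\xi\,dv\Bigr)\,\pi(e^{\varpi^{2r}X})\otimes\rho(\varpi^rw)\,dX\,dw .
\]

All lattices in $\X$ will be sums of a lattice in $\g$ and a lattice in $V$. Let $\Lambda\subset\Lambda'$ be two of them. For large $r$, the operators $\pi(e^{\varpi^{2r}X})\otimes\rho(\varpi^rw)$ give an action of the finite abelian group $\Lambda^\perp/\Lambda'^\perp$ on the finite-dimensional image of $\PP_r[\Lambda']$. The operators $\PP_r[m+\Lambda]$, $m\in\Lambda'$, project onto its eigenspaces. So for any finite collection of sets $E$ and all large $r$, the $\PP_r[E]$ are projectors of finite rank, and $\PP_r[E]\PP_r[E']=\PP_r[E\cap E']$. The definition gives
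\begin{equation}\label{eq:cov}
\Pi_r(g)\PP_r[E]\Pi_r(g)^{-1}=\PP_r[gE],\qquad\pi(a_1)\PP_{r+1}[E]\pi(a_1)^{-1}=\PP_r[\kappa^{-1}E].
\end{equation}

\begin{lemma}\label{l:freq}
The following hold for large $r$.
\begin{enumerate}
\item If $E$ contains no nilpotent point, then $\PP_r[E]=0$.
\item Let $\Y$ range over a compact subset of $\h\oplus\uu$, and suppose that $\psi(\nu(m)(\Y))$ is independent of $m\in E$. Then $\Pi_r(e^{\varpi^{2r}\Y})$ acts on the image of $\PP_r[E]$ by this scalar.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows by computing the rank of $\PP_r[E]$ from the local character expansion at $1$.

For (2), we may subdivide $E$ into small cosets and treat $\Y\in\uu$ and $\Y\in\h$ separately. The claim is then immediate for $\Y\in\uu$, and for the factor $\pi$. For the factor $\omega$ and $\Y=Y\in\h$, fix a small lattice $\Lambda_0\subset V$. The relevant eigenspace of $\rho$ is spanned by vectors $\rho(u)w_0$, where $u=\varpi^{-r}v$, the vector $v$ lies in the given coset, and $w_0$ lies in the finite-dimensional space $\rho^{\Lambda_0}$. Put $g=e^{\varpi^{2r}Y}$. For large $r$, both $\omega(g)$ and $\rho(gu-u)$ fix $w_0$. Hence
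\[
\omega(g)\rho(u)w_0=\rho(gu)w_0=\psi(\tfrac12\langle gu,u\rangle)\rho(u)w_0=\psi(\tfrac12\langle Yv,v\rangle)\rho(u)w_0.\qedhere
\]
\end{proof}

\subsection{A local character expansion}
Put $\tau_r(g,E)=\tr(\Pi_r(g)\PP_r[E])$. For $g\in hU$, this expression involves only $\theta_\pi$ and $\omega(h)$. It therefore makes sense for any quasi-character $\theta$ and any Weil section $\omega$, and we work in that generality. We have $\tau_r(ygy^{-1},yE)=\tau_r(g,E)$ for $y\in\HH$.

Fix a semisimple element $t\in H$ and a small domain $\dd\subset\h_t$. Suppose that $\theta(te^X)=\hat\mu(X)$ on an invariant open set containing $\dd+\uu_t$, where $\mu$ is a finite combination of orbital measures on $\g_t$. For small enough $\dd$ we can always take $\mu=\sum c_{\theta,O}(t)\mu_O$. Let $\mu_r$ be the image of $\mu\otimes dv$ on $\X^t$ under $(\xi,v)\mapsto(\varpi^{2r}\xi,\varpi^rv)$.

\begin{proposition}\label{p:trace}
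For $\Y$ in a compact subset of $\dd+\uu_t$ and all large $r$,
\[
\tau_r(te^{\Y},E)=\Theta_\omega(t)\int_{E\cap\X^t}\psi_r(\nu(m)(\Y))\,d\mu_r(m).
\]
\end{proposition}
\begin{proof}
We may assume that $E=E_\g\times E_V$ is a coset of a lattice, and treat the two factors separately.

The map $(X',X)\mapsto e^{-X'}te^Xe^{X'}$ on $(1-t)\g\times\g_t$ is a local isomorphism at $(0,\Y)$. So for small $X\in\g$, the element $te^{\Y}e^X$ is conjugate to $te^{\Y+\ell(X)}$. Here $\ell$ is a submersion, whose linear part $\ell_0$ is the projection to $\g_t$ followed by $\ad\Y/(1-e^{-\ad\Y})$. Cut the support of the integral defining $\PP_r$ into cosets of $\varpi^{2r}\Lambda$, for a fixed lattice $\Lambda$, so that the integrand's scalar factor is constant on each. For large $r$, the maps $\ell$ and $\ell_0$ push the Haar measure of each coset to the same measure. Replacing $\ell$ by $\ell_0$ and applying Fourier inversion, we find that the first factor equals
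\[
\int_{\g_t}\psi((\xi,\Y))\,1_{E_\g}(\varpi^{2r}B\xi)\,d\mu(\xi).
\]
Here $B$ is a power series in $\ad\Y$ with constant term $1$.

For the second factor, apply (W1) on $(1-t)V$ and (W2) on $V^t$. For large $r$ the first space contributes $\Theta_\omega(t)$. The second contributes
\[
\int_{V^t}\psi_r(\varphi_{\Y}(\varpi^rv))\,1_{E_V}(\varpi^rv)\,dv,
\]
where $\varphi_{\Y}$ is the polynomial of degree at most two with $\tr(\omega_0(e^{\Y})\rho(w))=\int\psi(\varphi_{\Y}(v)+\langle w,v\rangle)\,dv$ that is obtained from (W2). Its coefficients are analytic in $\Y$. View $\Y=Y+N$ as the affine vector field $v\mapsto Yv+N_1$, that is, as an endomorphism of $V^t\oplus F$. Then $\mathsf b(\Y)$ is a measure-preserving affine transformation of $V^t$, and
\[
\varphi_{\Y}(\mathsf b(\Y)v)=\nu(0,v)(\Y).
\]
Indeed, this is an analytic identity on the Lie algebra of $\mathrm{Sp}(V^t)\ltimes\mathrm{Heis}(V^t)$, and it is equivariant under translations. When $Y$ is invertible, a translation reduces it to \eqref{eq:cayley}. The general case follows by continuity.

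After this change of variables we have the stated formula with amplitude $1_E(B\xi,\mathsf b(\Y)v)$ in place of $1_E(\xi,v)$. The critical points of $\nu(\cdot)(\Y)$ along the orbits of $G_t\times V^t$ are the zeros of the vector field $\Y$. These are fixed by $B$ and $\mathsf b(\Y)$. Lemma \ref{l:phase} finishes the proof.
\end{proof}

\begin{proposition}\label{p:reduce}
Let $U_0\subset U$ be a compact open subgroup and $C\subset R$ a compact open set. Let $E\subset\X$ be compact open, with $E\cap\X_0=U_0C$. Let $Y$ range over a compact subset of $\dd$ such that $h=te^Y$ normalizes $U_0$. Then for all large $r$,
\[
\Av_{u\in U_0}\tau_r(hu,E)=D^U(t)\,\Theta_\omega(t)\int_{R^t\cap\kappa^{-r}C}\psi(\nu_H(m)(Y))\,d\mu^R(m).
\]
\end{proposition}
\begin{proof}
Put $\uu'=(1-t)\uu$. The map $(N',N)\mapsto e^{N'}te^{Y+N}e^{-N'}$ is triangular for the grading. It is therefore a bijection $\uu'\times\uu_t\to hU$, with Jacobian $D^U(t)$. Let $K$ be the preimage of $hU_0$. By Proposition \ref{p:trace}, the left side is $D^U(t)\Theta_\omega(t)\vol(U_0)^{-1}$ times
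\begin{equation}\label{eq:red}
\int_{\uu'}\int_{\uu_t}\int_{\X^t}1_K(N',N)\,1_E(e^{N'}m)\,\psi_r(\nu(m)(Y+N))\,d\mu_r(m)\,dN\,dN'.
\end{equation}

At a critical point in $(N,m)$ we have $m=nm_1$, with $n\in U_t$ and $m_1\in R^t$, and the vector field $\Ad(n^{-1})(Y+N)$ vanishes at $m_1$. The field $Y$ is tangent to $R$, while $\uu$ acts freely and transversally to $R$. Hence $Y+N=\Ad(n)Y$. If also $e^{N'}m\in E$, then $e^{N'}n\in U_0$, so $(N',N)\in K$. By Lemma \ref{l:phase}, we may thus replace $K$ by $\Lambda'\times\Lambda$ for any lattices with $K\subset\Lambda'\times\Lambda$. We choose $\Lambda'$ large, and then $\Lambda$ large.

The integral over $N\in\Lambda$ restricts $m$ to the set where $\nu_U(m)\in\varpi^{2r}\Lambda^\perp$. The orbits of $G_t\times V^t$ are transversal to $\X_0^t$, and this group preserves $\mu_r$. So it sweeps out that set from $\X_0^t$ by displacements of size $\varpi^{2r}\Lambda^\perp$. For large $\Lambda$ and $r$, such displacements change neither the amplitude nor $\psi_r(\nu(m)(Y))$. The integral therefore becomes one over $\X_0^t=U_t\times R^t$. By the definition of the reduced Liouville measure, it is taken against $dn\,d(\kappa^r_*\mu^R)$. Since $\nu(nm_1)(Y)=\nu_H(m_1)(Y)$, the expression \eqref{eq:red} equals
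\[
\int_{\uu'}\int_{U_t}1_{U_0}(e^{N'}n)\,dn\,dN'\cdot\int_{R^t\cap C}\psi_r(\nu_H(m_1)(Y))\,d(\kappa^r_*\mu^R)(m_1).
\]
The first factor is $\vol(U_0)$.
\end{proof}

\section{A finite complex for the Euler--Poincar\'e multiplicity}\label{sec4}
From now on $\D$ is coisotropic.

\subsection{A complex of lattices}
Let $\mathbb E$ be the direct sum of the following self-dual representations of $H$: the graded pieces of $\s$, of $\uu$ and of $\g_{\le-2}$, the modules $S$ and $\h^*$, and one faithful self-dual module. It contains $R$. Extend $\kappa$ from $R$ to $\mathbb E$ by letting it act by $\varpi^2$ on $\h^*$ and by $\varpi$ on the remaining summands. For a lattice $L$, put $L[k]=\kappa^{-k}L$.

Let $\mathcal B$ be the extended building of $H$. By Landvogt \cite[Theorem 2.2.1]{Lan00}, there is an equivariant map from $\mathcal B$ to the product of the spaces of norms on these summands, which sends each apartment affinely into an apartment. Taking the maximum over the summands gives norms $|\cdot|_y$ on $\mathbb E$, for $y\in\mathcal B$, such that $y\mapsto\log|w|_y$ is continuous and convex. Put
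\[
L_y=\{w:|w|_y<1\},\qquad P=\{L_y:y\in\mathcal B\}.
\]
We order $P$ by inclusion and identify it with the simplicial complex of its chains. For a compact set $C\subset\mathbb E$ and $h\in H$, let $P_C^h$ be the subcomplex of lattices that contain $C$ and are fixed by $h$. We omit $h=1$ and $C=\emptyset$ from the notation.

\begin{lemma}\label{l:P}
The group $H$ has finitely many orbits on the simplices of $P$, with compact open stabilizers. If $C$ is a lattice, then $P_C$ is finite. Every $P_C^h$ is empty or contractible, and $P^h\ne\emptyset$ when $h$ is a compact element.
\end{lemma}
\begin{proof}
The action on $\mathcal B$ is cocompact, and a compact subset of $\mathcal B$ gives finitely many lattices. So $P$ has finitely many orbits of vertices. As $H$ preserves volume on $\mathbb E$, the volumes of the lattices in $P$ take finitely many values. The first two assertions follow.

The set $\mathcal B_C^h=\{y:hy=y,\ C\subset L_y\}$ is convex, and $y\mapsto L_y$ maps it to $P^h_C$. Give $P_C^h$ the topology with basic open sets $P_L^h$, for $L\in P_C^h$. The preimage of $P^h_L$ is $\mathcal B_L^h$, which is open in $\mathcal B^h_C$ and convex. It is also nonempty. Indeed, if $L=L_y$, then the circumcentre of the bounded orbit $h^{\mathbb Z}y$ lies in it.

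McCord's theorems \cite[Theorems 2 and 6]{McC66} now apply. They say that such a poset is weakly equivalent to its complex of chains, and that a map which is a weak equivalence over each member of a basis is a weak equivalence. Hence $P_C^h$ has the homotopy type of $\mathcal B_C^h$. The last assertion is the Bruhat--Tits fixed point theorem.
\end{proof}

\subsection{The coefficient system}
For $L\in P$, denote its components by subscripts. We have $\g=\g_{\le-2}\oplus[\uu,f]\oplus\s$. Put
\[
\widetilde L=(L_{\g_{\le-2}}\oplus[L_\uu,f]\oplus L_\s)\oplus(L_S\oplus L_{\uu,1})\subset\X,\qquad E_L=m_0+\widetilde L,\qquad U_L=\exp L_\uu .
\]
Multiply all the lattices of $P$ by one high power of $\varpi$. By the inverse function theorem, we may then assume that $U_L$ is a group preserving $E_L$, and that
\begin{equation}\label{eq:EL}
E_L\cap\X_0=U_L\cdot L_R .
\end{equation}
Fix $\pi$ and a Weil representation $\omega$. For large $r$, let $\V_L(r)\subset\W$ be the image under $\pi(a_r)$ of the space of $\Pi_r(U_L)$-invariants in $\PP_r[E_L]\W$. It is finite-dimensional.

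We need a second description of this space. Put
\[
U_L(r)=a_rU_La_r^{-1},\qquad K_L(r)=a_r\exp(\varpi^{2r}\widetilde L^\perp\cap\g_{\le0})a_r^{-1}\times\varpi^r(\widetilde L^\perp\cap V).
\]
The group $U_L(r)$ acts through $\Pi_0$, and $K_L(r)$ acts through $\pi\otimes\rho$. Then
\begin{equation}\label{eq:V}
\V_L(r)=\Av_{U_L(r)}\bigl(\W^{K_L(r)}\bigr).
\end{equation}
To see this, conjugate by $\pi(a_r)$ and factor $\exp(\varpi^{2r}\widetilde L^\perp\cap\g)$ according to $\g=\uu\oplus\g_{\le0}$. The $\g_1$-components of $\widetilde L^\perp\cap\g$ and of $\widetilde L^\perp\cap V$ agree, by our choice of $\widetilde L$. So on a vector fixed by the conjugated $K_L(r)$, the projector $\PP_r[E_L]$ acts as the $\Pi_r$-average over $\exp(\varpi^{2r}\widetilde L^\perp\cap\uu)$. This is a subgroup of $U_L$, and \eqref{eq:V} follows.

As $L$ and $r$ increase, $U_L(r)$ increases and $K_L(r)$ decreases. As $r\to\infty$, the first exhausts $U$ and the second shrinks to $1$. By \eqref{eq:V}, averaging over $U_{L'}(r')$ gives compatible maps $\V_L(r)\to\V_{L'}(r')$ for $L\subset L'$ and $r\le r'$. Moreover
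\[
\varinjlim_r\V_L(r)=\W_U.
\]
Attach to a simplex $\sigma$ the space $\V_{\min\sigma}(r)$, and let $\mathcal C(r)$ be the resulting chain complex. The limit of these complexes is $C_*(P)\otimes\W_U$. By Lemma \ref{l:P} this is a projective resolution of $\W_U$. Taking $U$-coinvariants is exact, so
\begin{equation}\label{eq:lim}
H_*(\HH,\W)=\varinjlim_rH_*(\mathcal C(r)_H).
\end{equation}
The dual of the left side is $\Ext^*_{\HH}(\W,\mathbb C)$.

For large $j$, put $H_L(j)=\exp(\varpi^{2j}L_{\h^*}^\perp)$. These groups decrease with $L$, and $H_L(j)$ fixes every lattice of $P$ containing $L$. The next lemma says that, on a bounded part of $P$, the coefficient system is a direct sum indexed by frequencies.

\begin{lemma}\label{l:diag}
Let $B\subset P$ be finite and let $k_1\ge0$. For large $r$ there are a finite set $\mathcal M$ of nilpotent points of $R$, vector spaces $\V_m$ for $m\in\mathcal M$, and isomorphisms
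\[
\V_L(r+i)\cong\bigoplus_{m\in\mathcal M\cap L[i]}\V_m\qquad(L\in B,\ i=0,1)
\]
under which the transition maps are the inclusions. For $0\le k\le k_1$, the $H_L(r-k)$-invariants correspond to the summands with $\nu_H(m)\in L[-k]$.
\end{lemma}
\begin{proof}
Put $E_{L,i}=\kappa^{-i}E_L$ and $U_{L,i}=a_iU_La_i^{-1}$. By \eqref{eq:cov}, $\V_L(r+i)$ is identified with the $\Pi_r(U_{L,i})$-invariants in $\PP_r[E_{L,i}]\W$. By \eqref{eq:EL}, $E_{L,i}\cap\X_0=U_{L,i}\cdot L[i]_R$.

Choose a compact open subgroup $U'\subset U$ containing all the $U_{L,i}$, and a $U'$-stable compact open set $E'$ containing all the $E_{L,i}$. Partition $E'$ into cosets of a lattice $\Lambda$ such that $U'$ permutes the cosets. Take $\Lambda$ so small that each $E_{L,i}$ is a union of cosets, and that $\nu_H$ is constant modulo every $L[-k_1]$ on each coset. Map all the spaces $\V_L(r+i)$ to the $U'$-coinvariants of $\PP_r[E']\W$. These maps commute with the transition maps.

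A coset with no nilpotent point in $\X_0$ contributes nothing to any of these spaces. Indeed, it is a union of smaller cosets, each of which either has no nilpotent point or has $\nu_U$ bounded away from $0$. By Lemma \ref{l:freq}, the corresponding eigenspace is zero in the first case. In the second, a small subgroup of $U$ acts on it by a nontrivial character.

Every other $U'$-orbit of cosets that meets some $E_{L,i}$ contains a coset $m+\Lambda$ with $m\in R$ nilpotent. Choose one such $m$ for each orbit. Let $\V_m$ be the space of invariants in $\PP_r[m+\Lambda]\W$ under the stabilizer of $m+\Lambda$ in $U'$. For $u\in U'$, we have $um\in E_{L,i}$ if and only if $u\in U_{L,i}$ and $m\in L[i]$. So the orbit meets $E_{L,i}$ exactly when $m\in L[i]$. In that case its cosets in $E_{L,i}$ form one $U_{L,i}$-orbit, and the stabilizer of $m+\Lambda$ lies in $U_{L,i}$. This proves the first assertion. The second follows from Lemma \ref{l:freq}(2).
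\end{proof}

\subsection{Stabilization}

\begin{proposition}\label{p:stab}
For large $r$, the map $\mathcal C(r)_H\to\mathcal C(r+1)_H$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
We first find integers $k_0,d\ge0$ with the following property.
\begin{itemize}
\item[$(*)$] If $L\in P$ and $m\in L[1]_R$ is nilpotent with $\nu_H(m)\in L[-k_0]$, then some $L'\in P$ contains both $m$ and $L[-d]$.
\end{itemize}
It suffices to treat one lattice $L$. The nilpotent points of $L[1]\cap\Sigma$ form a compact set of unstable points. By Lemma \ref{l:git}(1), this set is covered by finitely many open sets $hL_R$ with $h\in H$. By compactness, their union contains all the points $m$ in $(*)$ once $k_0$ is large. Take $d$ such that these lattices $hL$ all contain $L[-d]$.

The map $\mathcal C(r)\to\mathcal C(r+1)$ is injective by Lemma \ref{l:diag}. Let $\mathcal Q(k)$ be the chain complex with coefficients
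\[
\V_L(r+1)^{H_L(r-k)}/\V_L(r)^{H_L(r-k)},\qquad L=\min\sigma.
\]
The group $H_L(r-k)$ is a normal subgroup of $H_\sigma$. Hence $\mathcal Q(k)_H$ is the cokernel of $\mathcal C(r)_H\to\mathcal C(r+1)_H$ for every $k$, compatibly with the natural maps $\mathcal Q(k)\to\mathcal Q(k')$ for $k'\le k$.

Fix $L_*\in P$, $l\ge0$ and $k\ge k_0+d$. We claim that, for large $r$, a cycle of $\mathcal Q(k)$ supported on $P_{L_*[-l]}$ bounds in $\mathcal Q(k-d)$ a chain supported on $P_{L_*[-l-d]}$. Apply Lemma \ref{l:diag} with $B=P_{L_*[-l-d]}$, and consider the component indexed by $m$. If this component of the cycle is nonzero, some $L\supset L_*[-l]$ has $m\in L[1]$ and $\nu_H(m)\in L[-k]$. Then $(*)$ shows that the smaller of the two complexes
\[
\{L'\in B:m\in L'[i],\ \nu_H(m)\in L'[d-k]\},\qquad i=0,1,
\]
is nonempty. Both have the form $P_C$, so both are contractible. The $m$-component of $\mathcal Q(k-d)$ over $B$ is the tensor product of $\V_m$ with their relative chain complex, which is acyclic. This proves the claim.

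Put $k_1=k_0+(\dim P+1)d$. By induction on $j$ we construct equivariant maps
\[
s_j:\mathcal Q_j(k_1)\to\mathcal Q_{j+1}(k_1-(j+1)d)
\]
such that $\partial s_j+s_{j-1}\partial$ is the natural map. We require that $s_j$ send chains on $\sigma$ to chains supported on $P_{L[-(j+1)d]}$, where $L=\min\sigma$. For a chain $z$ on $\sigma$, the chain $z-s_{j-1}\partial z$ is a cycle supported on $P_{L[-jd]}$, so the claim provides a primitive. Choose it linearly in $z$, average this choice over $H_\sigma$, and extend by equivariance. Only finitely many instances of the claim are used, so one bound on $r$ suffices.

Thus $\mathcal Q(k_1)\to\mathcal Q(k_0)$ is equivariantly null-homotopic. On coinvariants it is the identity of the cokernel, which is therefore acyclic.
\end{proof}

Put $\Phi_{L,r}(h)=\Av_{u\in U_L}\tau_r(hu,E_L)$. If $h$ fixes $L$, this is the trace of $h$ on $\V_L(r)$. By \eqref{eq:lim} and Proposition \ref{p:stab}, the groups $\Ext^i_{\HH}(\W,\mathbb C)$ are finite-dimensional and vanish for $i>\dim P$. For large $r$ we obtain
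\begin{equation}\label{eq:EP}
\EP(\pi)=\sum_{\sigma\in H\backslash P}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\int_{H_\sigma}\Phi_{\min\sigma,r}(h)\,dh .
\end{equation}

\section{Geometric expansion and a reduction to the Lie algebra}\label{sec5}

\subsection{An infinitesimal linear form}
Let $\dd\subset\h$ be a domain. Consider a simplicial complex on which $H$ acts with compact open stabilizers, each stabilizer fixing its simplex pointwise. A \emph{truncation} over $\dd$ is an equivariant family of subcomplexes $\Delta(Y,m)$, indexed by $(Y,m)\in\dd\times R$, with the following properties.
\begin{itemize}
\item Each $\Delta(Y,m)$ is empty or contractible, and $\Delta(Y,m_0)\ne\emptyset$.
\item The sets $\Xi_\sigma=\{(Y,m):\sigma\in\Delta(Y,m)\}$ are compact open, and they are empty outside finitely many orbits of simplices $\sigma$.
\end{itemize}
For example, identify $\h$ with $\h^*\subset\mathbb E$. Then $\Delta(Y,m)=P_{\{\varpi^kY,\,m\}}$ is a truncation for large $k$, by Lemmas \ref{l:git} and \ref{l:P}. For a finite combination $\mu$ of orbital measures, put
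\[
I_r(\Delta,\mu)=\sum_{\sigma\bmod H}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\int_{(Y,\kappa^rm)\in\Xi_\sigma}\psi(\nu_H(m)(Y))\,dY\,d\mu^R(m).
\]

\begin{lemma}\label{l:euler}
Let $\varphi$ be a bounded invariant measurable function on $\dd\times R$. The sum
\[
\sum_{\sigma\bmod H}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\int_{\Xi_\sigma}\varphi\,dY\,d\mu^R
\]
is the same for all truncations that are nonempty wherever $\varphi\neq0$. It is zero if $A$ is not anisotropic.
\end{lemma}
\begin{proof}
The sum converges absolutely. Since the orbits of $H$ are locally closed, we may disintegrate the measure into invariant measures on orbits. Consider the orbit of a point $(Y,m)$, with stabilizer $T$. We may assume that $Y$ is regular semisimple and that the sum for this orbit converges absolutely. That sum is
\[
\varphi(Y,m)\sum_{\sigma\in T\backslash\Delta(Y,m)}\frac{(-1)^{\dim\sigma}}{\vol T_\sigma}.
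\]
As $T$ is a closed subgroup of a torus, $T=T_c\times\mathbb Z^k$ with $T_c$ compact. Every $T_\sigma$ lies in $T_c$, so absolute convergence forces $\mathbb Z^k\backslash\Delta(Y,m)$ to be a finite cell complex. The last sum is its Euler characteristic divided by $\vol T_c$. As $\Delta(Y,m)$ is contractible, this is $1/\vol T_c$ if $k=0$, and $0$ otherwise. Finally, $A\subset T$.
\end{proof}

Fix homogeneous generators of $F[\g]^G$. We say that $\mu$ has \emph{size at most $k$} if they are bounded by $1$ on $\varpi^{2k}\operatorname{supp}\mu$.

\begin{proposition}\label{p:trunc}
There is a number $j(\mu,\dd)$ with the following property. For every truncation $\Delta$ there is $r_0$ such that $I_r(\Delta,\mu)=j(\mu,\dd)$ whenever $\mu$ has size at most $k\ge0$ and $r\ge r_0+k$.
\end{proposition}
\begin{proof}
It suffices to prove that $I_r(\Delta,\mu)=I_r(\Delta',\mu)$ in such a range, for any two truncations. Independence of $r$ then follows by taking $\Delta'(Y,m)=\Delta(Y,\kappa m)$.

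Choose generators of $F[\h\oplus R]^H$ that are homogeneous for the action of $\kappa$ on $R$. Let $\mathcal U\subset\dd\times R$ be the set where those of positive weight have absolute value at most $\varepsilon$. It is invariant, open and closed. Given $l$, for small $\varepsilon$ the points $(Y,\kappa^{-l}m)$ with $(Y,m)\in\mathcal U$ have invariants bounded independently of $l$. By Lemma \ref{l:git}(2), every point of $\mathcal U$ is therefore conjugate into $C_1\times\kappa^lC_2$. Here $C_1\subset\dd$ and $C_2\subset R$ are compact sets independent of $l$. Hence both truncations are nonempty on $\mathcal U$ for small $\varepsilon$. By Lemma \ref{l:euler}, the region $(Y,\kappa^rm)\in\mathcal U$ contributes equally to the two sums.

What remains is a finite sum of integrals of $\psi_r(\nu_H(m)(Y))$ over the fixed compact sets $\Xi_\sigma\setminus\mathcal U$, against $dY\,d(\kappa_*^r\mu^R)$. We apply Lemma \ref{l:phase} with translations in $Y$ and Hamiltonian fields on $R$. A critical point satisfies $\nu_H(m)=0$ and $Ym=0$. If $m$ is also nilpotent, then it is unstable, and $(Y,m)\in\mathcal U$ by Lemma \ref{l:git}(1). So $\Xi_\sigma\setminus\mathcal U$ has no critical point near the nilpotent locus. For $r\ge r_0+k$ the measure is supported near that locus, and the integrals vanish.
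\end{proof}

The function $j(\mu,\dd)$ is additive in $\dd$, and it vanishes if $A$ is not anisotropic. For nilpotent $O$ it is invariant under translation of $\dd$ by $\fa$. The substitution $(Y,m)\mapsto(\varpi^2Y,\kappa^{-1}m)$ carries truncations to truncations, and gives
\begin{equation}\label{eq:hom}
j(\mu_O,\varpi^2\dd)=q^{-2\dim H+d(O)}\,j(\mu_O,\dd).
\end{equation}

\subsection{Descent to semisimple elements}
Let $\theta$ be a quasi-character and $\omega$ a Weil section on $\Omega$. Put
\[
J(\theta,\Omega)=\lim_{r\to\infty}\sum_{\sigma\in H\backslash P}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\int_{\Omega\cap H_\sigma}\Phi_{\min\sigma,r}(h)\,dh .
\]
By \eqref{eq:EP}, $\EP(\pi)=J(\theta_\pi,H)$.

Let $t$ be semisimple and let $\dd\subset\h_t$ be a small $Z_H(t)$-invariant domain. Harish-Chandra's descent says that $(y,Y)\mapsto yte^Yy^{-1}$ identifies $H\times^{Z_H(t)}\dd$ with an open and closed set $\Omega(t,\dd)$, with Jacobian $D^H(t)$. An invariant open and closed subset of $\Omega(t,\dd)$ has the same form. So the part of $\Omega$ that matters for $J$ lies in a finite disjoint union of such sets. The next proposition therefore shows that the limit exists. We put
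\[
w(t)=D^{\HH}(t)\,\Theta_\omega(t)\,[Z_H(t):H_t]^{-1}.
\]

\begin{proposition}\label{p:descent}
Suppose that $\theta(te^X)=\hat\mu(X)$ as in Proposition \ref{p:trace}. Then
\[
J(\theta,\Omega(t,\dd))=w(t)\,j_{\D_t}(\mu,\dd).
\]
\end{proposition}
\begin{proof}
If $t$ is not a compact element, neither is any $te^Y$, and $A_t$ is not anisotropic. Both sides then vanish. Suppose that $t$ is compact. By the descent formula, the sum defining $J$ equals
\[
\frac{D^H(t)}{[Z_H(t):H_t]}\sum_{\sigma\in H_t\backslash P}\frac{(-1)^{\dim\sigma}}{\vol(H_t\cap H_\sigma)}\int_{Y\in\dd,\ te^Y\in H_\sigma}\Phi_{\min\sigma,r}(te^Y)\,dY .
\]
The sets $\Omega(t,\dd)\cap H_\sigma$ are compact. So only finitely many terms occur, each with a compact range of integration. By Lemma \ref{l:P}, the complexes $\Delta(Y,m)=P^{te^Y}_{\{m\}}$, for $m\in R^t$, form a truncation for $\D_t$. By Proposition \ref{p:reduce} and \eqref{eq:EL}, the displayed expression is $w(t)I_r(\Delta,\mu)$ for large $r$.
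\end{proof}

\subsection{Proof of Theorem \ref{geom}}\label{s:geom}
The set $\Gamma$ has finitely many strata, indexed by the conjugacy classes of descendants. Near $x$, the stratum of $x$ consists of the classes $xa$, with $a\in A_x$ small. We give it the image of the measure $[Z_H(x):H_x]^{-1}da$, where $A_x$ has volume $1$. These local definitions are consistent. They describe the Haar measure on $C_{\D_x}$ divided by the order of the finite group $N_H(\D_x)/H_x$. Put
\[
\ZZ(s,\theta,\Omega)=\int_{\Gamma\cap\Omega}D^{\HH}(x)\,\Theta_\omega(x)\sum_On_O(\D_x)\,c_{\theta,O}(x)\,\delta(x)^s\,dx .
\]
We define the constants $n_O(\D)$ by induction on $\dim G+\dim S$, and prove at the same time the following statement. It contains Theorem \ref{geom}.
\begin{itemize}
\item[(G)] The integral $\ZZ(s,\theta,\Omega)$ converges absolutely for $\operatorname{Re}s>0$. It extends holomorphically to a neighbourhood of $0$, and $\ZZ(0,\theta,\Omega)=J(\theta,\Omega)$.
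\end{itemize}
If $A$ is not anisotropic, then neither is any $A_x$. Both sides vanish, and we put $n_O(\D)=0$. So assume that $A$ is anisotropic.

For a small domain $\dd\subset\h$ and a nilpotent orbit $O$, consider $\theta=\hat\mu_O\circ\log$ and $\omega=\omega_0$ on $\exp\dd$. By Proposition \ref{p:descent}, $J(\theta,\exp\dd)=j(\mu_O,\dd)$. Let $\ZZ'_\D(s,O,\dd)$ be the part of $\ZZ(s,\theta,\exp\dd)$ that comes from $x\notin C_\D$. It involves only constants that are already defined.

Now let $t$ be any semisimple element, and let $x=te^Y$ with $Y\in\h_t$ small and semisimple. The function $D^{\HH}$ is multiplicative under descent, and so is $\Theta_\omega$, by \eqref{eq:mult}. Also
\[
c_{\theta,O'}(x)=\sum_Oc_{\theta,O}(t)\,c_{\hat\mu_O,O'}(Y).
\]
If $Y\in\fa_t$, then $\delta(x)=\delta(t)$. Otherwise $\delta(x)$ is the function $\delta$ of $\D_t$, evaluated at $e^Y$. Consequently
\[
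\ZZ(s,\theta,\Omega(t,\dd))=w(t)\sum_Oc_{\theta,O}(t)\Bigl(\ZZ'_{\D_t}(s,O,\dd)+\delta(t)^s\,n_O(\D_t)\vol(\dd\cap\fa_t)\Bigr).
\]
Compare this with Proposition \ref{p:descent}. We see that (G) holds near $t$, provided that $\ZZ'_{\D_t}$ has the stated analytic properties and that the following identity holds for $\D_t$:
\begin{equation}\label{eq:n}
j(\mu_O,\dd)=\ZZ'(0,O,\dd)+n_O\vol(\dd\cap\fa).
\end{equation}
By induction this is known when $t\notin C_\D$. So (G) holds for every $\Omega$ disjoint from $C_\D$, and it remains to establish \eqref{eq:n} for $\D$ itself.

Write $\h=\fa\oplus\h'$ as a sum of ideals. Take $\dd=\dd_A\times\dd'$, where $\dd_A$ is a lattice and $0\in\varpi^2\dd'\subset\dd'$. Let $\dd_1=\dd_A\times(\dd'\setminus\varpi^2\dd')$, which is disjoint from $\fa$. Put
\[
b_O=2(\dim H-\dim A)-d(O).
\]
By Lemma \ref{l:dim}, $b_O\ge b(\D)\ge0$, and $b_O=0$ only if $O$ is regular and $b(\D)=0$. Translation invariance and \eqref{eq:hom} give
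\begin{equation}\label{eq:shell}
j(\mu_O,\dd_1)=(1-q^{-b_O})\,j(\mu_O,\dd).
\end{equation}

Next we scale the integral over the stratum of $x=e^Y\notin C_\D$ by $Y\mapsto\varpi^2Y$. The measure, $D^{\HH}$, $\Theta_{\omega_0}$ and $c_{\hat\mu_O,O'}$ are multiplied by $q^{-1}$ to the respective powers
\[
2\dim A_x,\qquad2(\dim\HH-\dim\HH_x),\qquad\dim V^x-\dim V,\qquad\dim O'-\dim O.
\]
Only orbits $O'$ with $b_{O'}=0$ for $\D_x$ occur. For these, the four exponents add up to $2\dim H-d(O)$. The integrand is invariant under translation by $\fa$, and $\delta$ scales by $q^{-2}$. Summing a geometric series gives, for $\operatorname{Re}s>0$,
\[
\ZZ'(s,O,\dd)=\frac{\ZZ'(s,O,\dd_1)}{1-q^{-b_O-2s}},
\]
with absolute convergence. The numerator is holomorphic at $0$, with value $j(\mu_O,\dd_1)$.

If $b_O>0$, then \eqref{eq:shell} gives \eqref{eq:n} with $n_O=0$. If $b_O=0$, then \eqref{eq:shell} shows that the numerator vanishes at $0$. So the quotient is holomorphic there, and we define $n_O(\D)$ by \eqref{eq:n}.

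Finally, the difference $j(\mu_O,\dd)-\ZZ'(0,O,\dd)$ is additive in $\dd$, invariant under $\fa$, and zero on domains disjoint from $\fa$. Up to such domains, any small domain is a finite disjoint union of translates of products as above. Hence $n_O(\D)$ is independent of the choices, and \eqref{eq:n} holds for all small domains. \qed

\section{The strong multiplicity one property}\label{sec6}
In this section $\D$ is principal and $G$ is quasi-split.

\subsection{Stable families}\label{s:stable}
Weil representations $\omega^\alpha$ for the data $\D^\alpha$ form a \emph{stable family} if the following holds. For semisimple $x\in H^\alpha(F)$ with $1+x$ invertible on $V$, the number $c_{\omega^\alpha}(x)$ depends only on the geometric conjugacy class of $x$ in $H$. This parallels Adams's definition of stable conjugacy in the metaplectic group \cite{Ada98}. If $V=0$, one can take each $\omega^\alpha$ trivial on $H^\alpha(F)$.

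Suppose that $V$ is a skew-Hermitian space over a quadratic \'etale algebra $F'$ and that $H$ acts through its unitary group. Use Kudla's splitting \cite{Kud94}, with one splitting character $\eta$ for all $\alpha$. Then $c_{\omega^\alpha}(x)$ is $\eta(z)|z|_{F'}^{-1/2}$ with $z=\det_{F'}\frac{1+x}2$, up to the conventions for $\eta$ and a fixed character of $\det_{F'}x$. Indeed, restriction to maximal tori reduces this to the character formula in rank one (see \cite[\S\S4.1 and 5.2]{Le25b}). So this family is stable, and the same holds for direct sums of such spaces.

\subsection{Stabilizers in $\Sigma$}
In this subsection we work over $\bar F$. The map $\Sigma\quo H\to\cc$ is finite and birational, hence an isomorphism. Since $\dim\Sigma=\dim H+\rk G$, we have $d_{\rm reg}=2\dim H$. By Lemma \ref{l:dim}, $\chi$ is equidimensional, hence flat. Also $C_\D=1$.

We use Luna's slice theorem \cite{Lun73} in the following form. Let $z\in\Sigma$ have closed orbit, let $K$ be its stabilizer, and let $W$ be a $K$-stable complement to $\h z$. Then $W\quo K\to\cc$ is \'etale at the origin, and $\Sigma$ pulls back to $H\times^KW$ near the origin. There are finitely many conjugacy classes of such stabilizers.

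If a torus $T\subset H$ fixes $(\xi,v)\in\Sigma$, then $\xi$ commutes with $T$. It is also orthogonal to $\mathfrak t$, because $\nu_H(\xi,v)=0$. Hence
\begin{equation}\label{eq:codim}
\operatorname{codim}\chi(\Sigma^T)\ge\dim T .
\end{equation}

\begin{lemma}\label{l:stabilizer}
Let $K$ be the stabilizer of a point $z\in\Sigma$ with closed orbit. Then $K$ is connected. If $K\neq1$, it has a cocharacter whose positive weights on $\g\oplus V$ have odd sum.
\end{lemma}
\begin{proof}
\emph{Connectedness.} The general fibre of $W\to W\quo K$ is one free orbit. So $W\quo K^\circ\to W\quo K$ is a Galois cover with group $K/K^\circ$, and this group fixes the origin. Suppose that $K\ne K^\circ$. The base is smooth at the origin. By purity, the cover is ramified, with some index $n>1$, along a divisor through the origin. Let $p\in\bar F[\cc]$ be an irreducible equation of the image of this divisor.

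By equidimensionality, each component of $p\circ\chi=0$ dominates the hypersurface $p=0$. Being closed and invariant, it contains the closed orbit over every point of that hypersurface. Its multiplicity can therefore be computed on the slice, at a general point of the branch divisor, and is divisible by $n$. So $p\circ\chi=p_1^n$ for a polynomial $p_1$ on $\Sigma$. As $H$ is connected, $p_1$ is invariant. This contradicts the irreducibility of $p$.

\emph{Reduction to codimension one.} Let $W_0$ be a faithful $H$-module with trivial determinant. By flatness, the covariants $\Sigma\to W_0$ form a free graded $\bar F[\cc]$-module, of rank $\dim W_0$. At a point with closed orbit, their values fill out the invariants of the stabilizer in $W_0$. The determinant of a basis is thus a nonzero function on $\cc$ that vanishes exactly where the stabilizer is nontrivial.

Suppose that $K\ne1$. Replace $z$ by a point with closed orbit over a general point of a component of this divisor through $\chi(z)$. The new stabilizer is conjugate into the old one, so it suffices to treat the new $K$. It has rank one, by \eqref{eq:codim}. Write $W=W^K\oplus W'$. Then $W'\quo K$ is a line, and $\dim W'=\dim K+1$.

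\emph{The group $K$ is a torus.} Otherwise $K$ has type $A_1$, and $W'$ is a four-dimensional module without invariants. Binary cubics have nontrivial general stabilizer. So $K=\mathrm{SL}_2$ and $W'$ is the sum of two standard modules. Its invariant has degree $2$.

Write $z=(\xi,v)$, and let $\mathfrak l$ be the centralizer of the semisimple part of $\xi$. It contains $\mathfrak k$, and $\chi(z)$ is general in a divisor. Hence this divisor is a component of the discriminant, and $[\mathfrak l,\mathfrak l]=\mathfrak k$. As $\xi$ commutes with $\mathfrak k$, it is semisimple. The discriminant is a reduced equation of the divisor, so it vanishes to order exactly $2$ along $W'$.

On the other hand, $\mathfrak l$ contains no standard module. The $\g$-component of the point of $\Sigma$ corresponding to $w\in W'$ therefore lies in $\xi+\mathfrak l^\perp$ to first order. So it is conjugate to an element $\xi+O(w^2)$ of $\mathfrak l$. On $\mathfrak l$ near $\xi$, the discriminant is a unit times the Killing form of the $\mathfrak k$-component. It thus vanishes to order at least $4$, a contradiction.

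\emph{Parity.} Now $K=\mathbb G_m$. The plane $W'$ is self-dual with free general orbits, so its weights are $\pm1$. As $H$-modules, $\g=\g_0+2\uu$ and $\s=\g_0+\g_1$. Hence, as virtual $K$-modules,
\[
\g+V-2(\h+\uu)=\Sigma-\h=W-\mathfrak k .
\]
The sum of the positive weights of $\g\oplus V$ is therefore odd.
\end{proof}

\begin{corollary}\label{c:odd}
Let $x\in H$ be semisimple, with $x\neq1$ and $b(\D_x)=0$. Then $x\in A_x$, and $A_x$ has a cocharacter whose positive weights on $\g\oplus V$ have odd sum.
\end{corollary}
\begin{proof}
By Lemma \ref{l:dim}, $\chi(\Sigma^x)$ has codimension $\dim A_x$. Take $z\in\Sigma^x$ with closed $H_x$-orbit, lying over a general point of this image. Its $H$-orbit is closed, by Luna's criterion \cite{Lun75}. Its stabilizer $K$ contains $x$ and $A_x$, and has rank at most $\dim A_x$ by \eqref{eq:codim}. So $A_x$ is a maximal torus of the connected group $K$. As $x$ centralizes $A_x$, it lies in $A_x$. Finally, the cocharacter given by Lemma \ref{l:stabilizer} is conjugate into $A_x$.
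\end{proof}

\subsection{Cancellation away from the identity}

\begin{proposition}\label{p:cancel}
There is a constant $n$ such that $\sum_\alpha J(\theta^\alpha,H^\alpha)=n\,c_{\theta^1}(1)$ for every stable family of quasi-characters $(\theta^\alpha)$.
\end{proposition}
\begin{proof}
Apply (G) to each term. The identity element contributes only when $G^\alpha$ is quasi-split. In that case $c_{\theta^\alpha,O}(1)=c_{\theta^1}(1)$ for all regular $O$. So the identity elements together contribute $n\,c_{\theta^1}(1)$, with $n=\sum_{\alpha,O}n_O(\D^\alpha)$. We show that the other contributions cancel for each $s>0$.

Let $x\ne1$ lie in the support of the integrand for some $\alpha$. By Corollary \ref{c:odd}, $x\in A_x$. After discarding a set of measure zero, we may assume that $Z_H(x)=Z_H(A_x)=H_x$ and that $1+x$ is invertible on $V$. The classes geometrically conjugate to $x$, in all the groups $H^\alpha(F)$, are then indexed by $H^1(F,H_x)$. They have the same torus $A_x$, so the measures on their strata correspond. It suffices to show that the sum of the integrand over $H^1(F,H_x)$ is zero.

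Since $A_x$ is central in $H_x$, the group $H^1(F,A_x)$ acts on $H^1(F,H_x)$. Twisting by a cocycle $\gamma$ with values in $A_x$ does not change the descendant at $x$, nor $D^{\HH}(x)$, nor $\delta(x)$. We compute its effect on the two other factors.

For a self-dual $A_x$-module $W$, let $\varsigma(W)\in X^*(A_x)/2$ be the sum of the weights, taking one from each pair $\pm w\neq0$. This element is Galois invariant. It defines an extension of $A_x$ by $\mu_2$, and hence a boundary map
\[
\eta_W:H^1(F,A_x)\to H^2(F,\mu_2)=\{\pm1\}.
\]
Because the family $(\theta^\alpha)$ is stable, twisting multiplies each $c_{\theta,O}(x)$ by the ratio of the Kottwitz signs. Kottwitz \cite{Kot83} computes this ratio from the double cover of the adjoint group on which half the sum of the positive roots is a character. The ratio is therefore $\eta_\g(\gamma)$.

Because the family $(\omega^\alpha)$ is stable, \eqref{eq:fresnel} shows that $\Theta_\omega(x)$ is multiplied by a ratio of Weil indices. The two forms involved are the $A_x$-invariant quadratic form $\langle\frac{x-1}{x+1}v,v\rangle$ on $(1-x)V$ and its twist by $\gamma$. They have the same rank and discriminant, so the ratio is that of their Hasse invariants. By Springer's formula (see \cite{Ser84}), this is the boundary of $\gamma$ for the spin cover, which is $\eta_V(\gamma)$.

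The integrand is thus multiplied by $\eta_{\g\oplus V}(\gamma)$. By Corollary \ref{c:odd}, $\varsigma(\g\oplus V)\ne0$. Since $A_x$ is anisotropic, the connecting map
\[
(X^*(A_x)/2)^{\mathrm{Gal}(\bar F/F)}\to H^1(F,X^*(A_x))
\]
is injective. By Tate--Nakayama duality, $\eta_{\g\oplus V}$ is then a nontrivial character. So the sum over $H^1(F,H_x)$ equals its own negative.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{p:cancel} and Section \ref{s:qc}, it remains to show that $n=1$. We test on a suitable stable family.

Choose a regular element $\xi\in\mathfrak t_{\rm qd}$ whose image $c\in\cc(F)$ lies in the open set over which $\chi$ is an $H$-torsor. The Lie algebra $\g^\alpha(F)$ has points over $c$ only if $G^\alpha$ is quasi-split. These points then form a single orbit $O$, because the Borel subgroups over $F$ are conjugate. Put $\xi_k=\varpi^{-2k}\xi$. Fix a small stable open and closed neighbourhood of the unipotent elements. On it, let $\theta^\alpha=\hat\mu_{\xi_k}\circ\log$ if $G^\alpha$ is quasi-split. Let $\theta^\alpha=0$ elsewhere and for all other $\alpha$. By Section \ref{s:qc}, this is a stable family with $c_{\theta^1}(1)=1$. Propositions \ref{p:descent} and \ref{p:cancel} give
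\[
n=\sum_{G^\alpha\text{ quasi-split}}j_{\D^\alpha}(\mu_{\xi_k},\dd^\alpha),
\]
where the domains $\dd^\alpha$ contain $0$ and do not depend on $k$.

Fix such an $\alpha$ and drop it from the notation. Choose a truncation $\Delta$. By Proposition \ref{p:trunc}, we may compute $j$ with $r=k+r_1$, for a fixed large $r_1$. Recall that $d(O)=2\dim H$. Substituting $\kappa^{-k}m$ for $m$, we get
\[
j(\mu_{\xi_k},\dd)=\sum_{\sigma\bmod H}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\,q^{2k\dim H}\int_{(Y,\kappa^{r_1}m)\in\Xi_\sigma}\psi_k(\nu_H(m)(Y))\,dY\,d\mu_O^R(m).
\]
At a critical point, $m\in\chi^{-1}(c)$ and $Ym=0$. As $H$ acts freely on $\chi^{-1}(c)$, we have $Y=0$. Freeness also shows that $\nu_H$ is a submersion on $R\cap(O\times S)$ at $m$.

For large $k$, Lemma \ref{l:phase} lets us replace the amplitude by $1_\Lambda(Y)1_{\Xi_\sigma}(0,\kappa^{r_1}m)$, where $\Lambda\subset\dd$ is a lattice. Integrating over $Y$ turns the measure into the fibre measure on $\nu_H^{-1}(0)$. On each free orbit, this is the Haar measure of $H$. The orbit of $m$ therefore contributes
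\[
\sum_{\sigma\bmod H}\frac{(-1)^{\dim\sigma}}{\vol H_\sigma}\vol\{h:\sigma\in\Delta(0,h\kappa^{r_1}m)\}=\sum_{\sigma\in\Delta(0,\kappa^{r_1}m)}(-1)^{\dim\sigma}.
\]
This complex is finite, because the orbit is closed and free. It is nonempty, hence contractible, once $r_1$ is large. So each orbit contributes $1$.

We conclude that $n$ is the total number of $H^\alpha(F)$-orbits on the sets of $F$-points of the twists $\chi^{-1}(c)^\alpha$. But $\chi^{-1}(c)$ is an $H$-torsor. Its twist has an $F$-point for exactly one $\alpha$, and these points then form one orbit. Hence $n=1$. \qed

\subsection{Proof of Corollary \ref{cor}}
The first assertion is Theorem \ref{main}. For the second, let $\pi$ be supercuspidal, with central character $\eta$. Then $\pi$ is a direct summand of $C_c^\infty(Z_GK\backslash G,\eta)$ for a small compact open subgroup $K$. Since $H\cap Z_G$ is anisotropic, $\HH$ acts on $Z_GK\backslash G$ with compact open stabilizers. So $\pi\otimes\omega$ is a summand of a direct sum of representations compactly induced from such subgroups, and it is projective. Hence $\EP(\pi)=m(\pi)$. The same holds for every $\alpha$. The nonnegative integers $d_\pi m(\pi)$ therefore add up to $1$. \qed

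\end{document}
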